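\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The planar Yang-Lee edge]{Divergence of the density of zeros at the planar Yang-Lee edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the 1971 prediction of Kortman and Griffiths that the density of Lee-Yang zeros of the square lattice Ising model diverges at the edge of its support. For any temperature above the critical one, let $\alpha$ be the limit of the first zero and $\nu$ the limiting distribution of zeros. We show that $\nu([\alpha,\alpha+\epsilon])\geq c\epsilon^{1-\delta}$ for some $\delta>0$, so that the Yang-Lee edge exponent is strictly negative. We also prove hyperscaling at the edge: $\nu([\alpha,\alpha+\epsilon])$ is comparable to the inverse square of the correlation length in the imaginary field $i(\alpha-\epsilon)$.
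\end{abstract}

\maketitle

\section{Introduction and main result}
In this paper, we show that above the critical temperature the Lee-Yang zeros of the planar Ising model accumulate with infinite density at the point where their support begins.

Fix $\beta\in(0,\beta_c)$, where $\beta_c$ is the critical inverse temperature on $\Z^2$. For finite $\Lambda\subset\Z^2$ and $\theta\in\mathbb{C}^\Lambda$, the partition function with free boundary conditions and external field $i\theta$ is
\begin{equation}
Z_\Lambda(\theta):=\sum_{\sigma\in\{-1,+1\}^\Lambda}\exp\Big[\beta\sum_{uv\in\Lambda}\sigma_u\sigma_v+i\sum_{u\in\Lambda}\theta_u\sigma_u\Big],
\end{equation}
where $uv$ runs over nearest-neighbor edges. A single number $\theta$ stands for a constant field. By the theorem of Lee and Yang \cite{LY52}, the zeros of $Z_\Lambda$ in that variable are real. We denote them by $\pm\alpha_j(\Lambda)$, with $0<\alpha_1(\Lambda)\leq\alpha_2(\Lambda)\leq\dots$. Jiang and Newman \cite{JN} proved that $\alpha_1(\Lambda)$ decreases to some $\alpha>0$ as $\Lambda\uparrow\Z^2$. This number is the \textbf{Yang-Lee edge}. Along the boxes $\Lambda=[-n,n]^2\cap\Z^2$, the measures $|\Lambda|^{-1}\sum_j\delta_{\alpha_j(\Lambda)}$ converge vaguely to a measure $\nu$ on $[\alpha,\infty)$, the \textbf{distribution of zeros}.

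It is expected that $\nu$ has a density of order $(\lambda-\alpha)^{\sigma_e}$ as $\lambda\downarrow\alpha$. Mean-field theory gives $\sigma_e=1/2$, so that the density vanishes at the edge. Kortman and Griffiths \cite{KG71} found from series expansions that on the square lattice it diverges instead. Fisher \cite{Fis78} then described the edge as a critical point obeying hyperscaling, and Cardy \cite{Car85} predicted $\sigma_e=-1/6$ from conformal invariance; see \cite{Car23} for a review, and \cite{Wan26} for a recent treatment starting from the scaling equation of the conformal theory. The zeros are understood rigorously on $\Z$ \cite{LY52}, on Cayley trees \cite{CHJR19}, and at very low temperature \cite{BBCKK04}. On $\Z^2$, Borgnia, Chung and Shapiro \cite{BCS26} recently located the edge, proving that $\alpha$ is of order $(\beta_c-\beta)^{15/8}$. We know of no earlier proof that the density diverges there, or even that it does not vanish.

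For $\theta\in[0,\alpha)$, let $G_\theta(y)$ be the limit as $\Lambda\uparrow\Z^2$ of the truncated correlation $\langle\sigma_0;\sigma_y\rangle$ in the field $i\theta$. We will see that it exists and is positive. The \textbf{susceptibility} and the \textbf{correlation length} are defined by
\begin{equation}
\chi(\theta):=\sum_{y\in\Z^2}G_\theta(y),\qquad \frac1{\xi(\theta)}:=-\lim_{n\to\infty}\frac1n\ln G_\theta((n,0)).
\end{equation}
We write $A\asymp B$ if $A/B$ lies between two positive constants depending only on $\beta$. Our main result is

\begin{theorem}\label{thm:main}
For each $\beta\in(0,\beta_c)$ there are $\delta,c,\epsilon_0>0$ such that, for all $\epsilon\in(0,\epsilon_0]$,
\begin{equation}\label{eq:main1}
\nu([\alpha,\alpha+\epsilon])\geq c\,\epsilon^{1-\delta}.
\end{equation}
Moreover, for these $\epsilon$,
\begin{equation}\label{eq:main2}
\nu([\alpha,\alpha+\epsilon])\asymp\xi(\alpha-\epsilon)^{-2}\asymp\epsilon^2\chi(\alpha-\epsilon).
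\end{equation}
\end{theorem}

\begin{remark}
The theorem assumes neither a density nor the existence of exponents. If $\nu([\alpha,\alpha+\epsilon])=\epsilon^{1+\sigma_e+o(1)}$, then it says that $\sigma_e<0$ and that $\xi$ has the exponent $(1+\sigma_e)/2$ predicted in \cite{Fis78}. We do not obtain the value $-1/6$. Our $\delta$ comes from a compactness argument and is not explicit.
\end{remark}

Let $im(\theta)$ be the infinite-volume magnetization in the field $i\theta$, so that $m'=\chi$. Integration and H\"older's inequality give the following corollary.

\begin{corollary}
For small $\epsilon$, we have $m(\alpha-\epsilon)\geq c\epsilon^{-\delta}$ and $\xi(\alpha-\epsilon)\leq C\epsilon^{-(1-\delta)/2}$. In no neighborhood of $\alpha$ does $\nu$ have a density in $L^p$ with $p>1/\delta$.
\end{corollary}

\begin{remark}
The subharmonicity method of \cite{PL74,GRS75} gives $\xi\leq C\epsilon^{-1/2}$. That bound is attained on $\Z$, and in \eqref{eq:main2} it corresponds to the borderline value $\sigma_e=0$. The main difficulty is to gain a power over it.
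\end{remark}

The next section contains the proof, which has three ingredients. The first is the idea of \cite{JN}: the signs and monotonicity of Ursell functions \cite{Shl86,CJN} control the thermodynamic limit all the way up to the first zero. We use it to treat imaginary fields below the edge as a positive, monotone system. The second is a pair of identities in that system (Lemma \ref{lem:cluster}), which lead to hyperscaling. The third is the subharmonicity of \cite{PL74,GRS75}. If $\xi$ grew like $\epsilon^{-1/2}$ over many scales, it would yield an upper bound on $G$ that the identities contradict (Lemma \ref{lem:geom}).

\section{Proof of the main result}
Throughout, $\|\cdot\|$ is the sup norm, and $c,C$ are positive constants that depend only on $\beta$ and on any indicated subscripts. Let $F_\Lambda(\theta):=-\ln[Z_\Lambda(\theta)/Z_\Lambda(0)]$ and
\begin{equation}
m^\Lambda_x:=\partial_xF_\Lambda,\qquad G^\Lambda_{xy}:=\partial_x\partial_yF_\Lambda,\qquad T^\Lambda_{xyu}:=\partial_x\partial_y\partial_uF_\Lambda,
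\end{equation}
where $\partial_x=\partial/\partial\theta_x$. Thus $\langle\sigma_x\rangle=im^\Lambda_x$, $\langle\sigma_x;\sigma_y\rangle=G^\Lambda_{xy}$, and the third cumulant is $-iT^\Lambda_{xyu}$. A set in place of an index means summation over that set, as in $G^\Lambda(A,A')$. We use the following known results.
\begin{enumerate}[(a)]
\item If $\Im\theta_x>0$ for all $x$, then $Z_\Lambda(\theta)\neq0$ and $\Im m_x^\Lambda\geq0$ \cite{LY52}.
\item For $\Lambda'\subset\Lambda$, all Taylor coefficients at $0$ of $F_{\Lambda'}$ and of $F_\Lambda-F_{\Lambda'}$ are nonnegative (\cite{Shl86}, and Theorem 1 of \cite{CJN} with its erratum).
\item $\alpha_1(\Lambda)\downarrow\alpha>0$, and along boxes the Taylor coefficients of $F_\Lambda'/|\Lambda|$ and of $m_0^\Lambda$ in a constant field have the same limits (Theorem 1 and Proposition 1 of \cite{JN}).
\item At $\theta=0$ the two-point function decays exponentially \cite{ABF87}.
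\end{enumerate}

By (b), the Taylor series of $F_\Lambda$ converges on $[0,\alpha_1(\Lambda))^\Lambda$. There $Z_{\Lambda'}>0$ for all $\Lambda'\subset\Lambda$, and all derivatives of $F_\Lambda$ are nonnegative and increase with $\theta$ and with $\Lambda$. For constant $\theta\in[0,\alpha)$, we denote their translation invariant limits by $m$, $G_{xy}=G(y-x)$ and $T_{xyu}$. Monotone convergence gives $m'=\chi$ and $\partial_\theta G(y)=\sum_uT_{0yu}$. By (c) and the Hadamard factorization of $Z_\Lambda$,
\begin{equation}
m(\theta)=\int\frac{2\theta}{\lambda^2-\theta^2}\,\nu(d\lambda).
\end{equation}

By (a) and the Schwarz lemma in a polydisk, $\sum_y|G^\Lambda_{0y}|\leq\Im m_0^\Lambda/\Im\theta$ for constant nonreal $\theta$. The functions $m_0^\Lambda$ preserve the upper and lower half-planes and converge on $(-\alpha,\alpha)$. So by Vitali's theorem they converge on $\mathcal{D}:=\mathbb{C}\setminus\{\theta\in\R:|\theta|\geq\alpha\}$, as do the $G^\Lambda_{0y}$, and
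\begin{equation}\label{eq:ward0}
\sum_y|G_\theta(y)|\leq\int\frac{2(\lambda^2+|\theta|^2)}{|\lambda^2-\theta^2|^2}\,\nu(d\lambda),\qquad\theta\in\mathcal{D},
\end{equation}
with equality for real $\theta$.

Since $G_\theta$ is even in $\theta$, it is an analytic function of $k:=\sqrt{\alpha^2-\theta^2}$ in the half-plane $\Re k>0$. We use $k$ as the parameter and write $G_k$, $\chi_k$, $m_k$. For real $k\in(0,\alpha/2]$, we have $\alpha-\theta\asymp k^2$ and $-d\theta/dk\asymp k$. Let $\tilde\nu$ be the image of $2\lambda^2\nu(d\lambda)$ under $\lambda\mapsto p=\lambda^2-\alpha^2$. Then \eqref{eq:ward0} gives
\begin{gather}
\sum_y|G_k(y)|\leq3\int\frac{\tilde\nu(dp)}{|p+k^2|^2},\qquad\Re k>0,\ |k|\leq\alpha,\label{eq:ward}\\
\int\frac{\tilde\nu(dp)}{(p+k^2)^2}\leq\chi_k\leq2\int\frac{\tilde\nu(dp)}{(p+k^2)^2},\qquad k\in(0,\alpha].\label{eq:chi}
\end{gather}

We first represent $G$ by a positive measure on clusters. The first identity below is a version of the random current formula for truncated correlations \cite{ABF87}; a recursion of this kind is also used in the erratum to \cite{CJN}. At zero field, the third identity is an instance of the switching lemma \cite{Aiz82}.

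\begin{lemma}\label{lem:cluster}
Let $\theta\in[0,\alpha_1(\Lambda))^\Lambda$. For $\cC\subset\Lambda$, put $a_u(\cC):=m_u^\Lambda-m_u^{\Lambda\setminus\cC}\in[0,m_u^\Lambda]$, where $m_u^{\Lambda\setminus\cC}:=0$ if $u\in\cC$. For $x,y\in\Lambda$, there is a nonnegative measure $\mu_{xy}$ on connected sets $\cC\ni x,y$ such that, for all $u\in\Lambda$,
\begin{equation}\label{eq:ids}
G^\Lambda_{xy}=\mu_{xy}(1),\qquad T^\Lambda_{xyu}=2\mu_{xy}(a_u),\qquad G^\Lambda_{xu}G^\Lambda_{uy}=\mu_{xy}\big(1_{u\in\cC}+a_u^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Take two replicas $\sigma,\sigma'$, and let $\Delta_x:=(\sigma_x-\sigma'_x)/2$. Then $G^\Lambda_{xy}=2\langle\Delta_x\Delta_y\rangle$. Write each edge weight as $1+(e^{\beta(\sigma_u\sigma_v+\sigma'_u\sigma'_v)}-1)$ and expand the product. Call an edge open if the second term is chosen, and let $\cC$ be the open cluster of $x$.

The second term vanishes unless $\sigma_u\sigma'_u=\sigma_v\sigma'_v$. So if $\Delta_x\neq0$, then $\sigma'=-\sigma$ on $\cC$, and the fields on $\cC$ cancel. Flipping both replicas on $\cC$ shows that the terms with $y\notin\cC$ sum to zero. Summing over everything outside $\cC$, we get the first identity with
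\begin{equation}\label{eq:mu}
\mu_{xy}(\cC):=2w_{xy}(\cC)\Big(\frac{Z_{\Lambda\setminus\cC}(\theta)}{Z_\Lambda(\theta)}\Big)^2,\qquad w_{xy}(\cC):=\sum_E\sum_{\sigma\in\{\pm1\}^{\cC}}\sigma_x\sigma_y\prod_{uv\in E}(e^{2\beta\sigma_u\sigma_v}-1).
\end{equation}
Here $E$ runs over the connected spanning edge sets of $\cC$. The product is a polynomial in the spins with nonnegative coefficients, so $w_{xy}\geq0$. Differentiating in $\theta_u$ gives the second identity.

Now insert $\sigma_u\sigma'_u$ in the same expansion. It equals $-1$ if $u\in\cC$, and otherwise it averages to $-(m_u^{\Lambda\setminus\cC})^2$. Dropping the superscript $\Lambda$, we obtain
\begin{align*}
\mu_{xy}\big(1_{u\in\cC}+(m_u-a_u)^2\big)&=-2\langle\Delta_x\Delta_y\sigma_u\sigma'_u\rangle=\langle\sigma_x\sigma_u\rangle\langle\sigma_y\sigma_u\rangle-\langle\sigma_x\sigma_y\sigma_u\rangle\langle\sigma_u\rangle\\
&=G_{xu}G_{uy}+m_u^2G_{xy}-m_uT_{xyu},
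\end{align*}
where the last step expresses moments through cumulants. Expanding the square and using the first two identities gives the third.
\end{proof}

Part (i) of the next lemma has the same form as Gladkov's three-point inequality for percolation \cite{Gla24}. Part (iii) carries the reflection argument of \cite{MMS77} over to imaginary fields.

\begin{lemma}\label{lem:ineq}
For $\theta\in[0,\alpha)$, the following hold.
\begin{enumerate}[(i)]
\item $T(A,A',A'')^2\leq4G(A,A')G(A',A'')G(A'',A)$ for all finite sets $A,A',A''$. This is also true in finite volume, for every $\theta\in[0,\alpha_1(\Lambda))^\Lambda$.
\item $G(x)G(y)\leq(1+m^2)G(x+y)$, and $\ln G(y)$ is convex in $\theta$.
\item $G(y)\leq16\chi/(1+\|y\|)^2$.
\item $\sum_y\sqrt{G(y)}\geq1/(\alpha-\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By \eqref{eq:ids} and the Cauchy-Schwarz inequality, $T_{xyu}\leq2\sqrt{G_{xy}G_{yu}G_{ux}}$. Now sum, and apply $\operatorname{Tr}(M_1M_2M_3)\leq\prod_l\|M_l\|_{\mathrm{HS}}$ to the blocks of the matrix $(\sqrt{G_{xy}})$.

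(ii) The inequality follows from \eqref{eq:ids} and $a_u\leq m$. By (b), each term in \eqref{eq:mu} is log-convex in $\theta$, and sums and limits preserve this property.

(iii) Let $R$ be the reflection in a horizontal, vertical or diagonal line through lattice sites. Let $\Lambda=R\Lambda$, and let $x,y$ lie strictly on the same side of the line. Repeat the expansion of Lemma \ref{lem:cluster} on that side, with $\sigma'_u:=\sigma_{Ru}$. The cluster of $x$ cannot reach the line, where $\sigma'=\sigma$. Hence
\[
G^\Lambda_{xy}-G^\Lambda_{x,Ry}=2\langle\Delta_x\Delta_y\rangle=2\sum_{\cC}w_{xy}(\cC)\frac{Z_{\Lambda\setminus(\cC\cup R\cC)}}{Z_\Lambda}\geq0.
\]
It follows that $G(y_1,y_2)\geq G(y_1+2,y_2)$ for $y_1\geq0$, and that $G(y_1,y_2)\geq G(y_1+1,y_2-1)$ for $y_1\geq y_2$. By symmetry, assume $r:=y_1\geq y_2\geq0$. The second inequality lets us move $y$, without decreasing $G$, until both coordinates are at least $(r-1)/2$. The first then gives at least $(r+1)^2/16$ points $z$ with $G(z)\geq G(y)$.

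(iv) Let $\Lambda$ be a box and $N(\theta):=\max_x\sum_y(G^\Lambda_{xy})^{1/2}$. By (i),
\begin{equation}\label{eq:ric}
\partial_\theta(G^\Lambda_{xy})^{1/2}\leq\sum_u(G^\Lambda_{xu})^{1/2}(G^\Lambda_{uy})^{1/2}.
\end{equation}
Therefore $N(\theta')\leq N(\theta)+\int_\theta^{\theta'}N^2$ for $\theta\leq\theta'<\alpha_1(\Lambda)$. Since $F_\Lambda''\leq|\Lambda|N^2$ diverges at the first zero, $N(\theta)\geq1/(\alpha_1(\Lambda)-\theta)$. Now use $G^\Lambda\leq G$ and let $\Lambda\uparrow\Z^2$.
\end{proof}

By (b), $G_k(y)$ is at least its zero-field value, which is positive. By (ii), the limit $\tau_k(y):=-\lim_nn^{-1}\ln G_k(ny)$ exists for $k\in(0,\alpha]$. It is homogeneous and subadditive in $y$, and $G_k(y)\leq(1+m_k^2)e^{-\tau_k(y)}$. As a function of $\theta\in[0,\alpha)$, it is nonnegative, nonincreasing and concave, and by (d) it is positive at $\theta=0$ for $y\neq0$. So $\tau_k$ extends to a norm on $\R^2$. We put
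\[
\kappa_k:=\tau_k((1,0))=1/\xi,\qquad L_k:=\lceil1/\kappa_k\rceil\asymp1/\kappa_k.
\]
The lattice symmetries give $\kappa_k\|y\|\leq\tau_k(y)\leq2\kappa_k\|y\|$.

We next bound $a_u(\cC)$ from below. The point is that deleting $\cC$ has at least as much effect as lowering the field on it. Call $\Gamma$ \textbf{admissible} for $k$ if, with $L=L_k$,
\begin{equation}
\Gamma\geq1/\theta\qquad\text{and}\qquad\Gamma^2\geq2L\sum_{r=0}^{L-1}\sup_{\|x\|\geq r}G_k(x).
\end{equation}

\begin{lemma}\label{lem:string}
Let $k\in(0,\alpha/2]$, let $L=L_k$, and let $\Gamma$ be admissible. For $\|v\|\geq L$ and $f:\Z^2\to[0,\infty)$,
\begin{equation}\label{eq:T}
\sum_uT_{0vu}f(u)\geq\frac{2L}{3\Gamma}\,G(v)\min_{\|w-v\|<L}\sum_uG(u-w)f(u).
\end{equation}
If $\sum_{\|x\|\leq DL}G(x)\geq\chi/2$ for some $D\in\mathbb{N}$, then for $\|y\|\geq5DL$,
\begin{equation}\label{eq:long}
\partial_\theta G(y)\geq c_D\|y\|\frac{\chi}{\Gamma}\,G(y),\qquad(G*G)(y)\geq c_D\frac{\|y\|}{L}\frac{\chi^2}{\Gamma^2}\,G(y).
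\end{equation}
\end{lemma}
\begin{proof}
Call $S=\{v_0,\dots,v_{L-1}\}$ a string from $v_0$ if $\|v_j-v_0\|=j$ for each $j$. Then $\|v_j-v_l\|\geq|j-l|$, so $G(S,S)\leq\Gamma^2$. A connected set that contains $v_0$ and a point at distance at least $L$ from $v_0$ contains a string from $v_0$. We claim that, for every string $S\subset\cC$,
\begin{equation}\label{eq:beur}
a_u(\cC)\geq\frac{G^\Lambda(u,S)}{3\Gamma}.
\end{equation}
To see this, consider the nonnegative fields $\theta-t1_S$ with $0\leq t\leq1/\Gamma$, and let $g(t)$ be the value of $G^\Lambda(u,S)$ there. By Lemma \ref{lem:ineq}(i) and monotonicity in the field, $-g'=T^\Lambda(u,S,S)\leq2\Gamma g$. Since $m_u^{\Lambda\setminus\cC}$ does not depend on $t$, (b) gives
\[
a_u(\cC)\geq m_u^\Lambda(\theta)-m_u^\Lambda(\theta-1_S/\Gamma)=\int_0^{1/\Gamma}g(t)\,dt\geq\frac{1-e^{-2}}{2\Gamma}\,g(0).
\]
This proves the claim.

Under $\mu_{0v}$, the set $\cC$ contains a string from $v$. For finitely supported $f$, \eqref{eq:T} follows from \eqref{eq:ids} and \eqref{eq:beur} on letting $\Lambda\uparrow\Z^2$. The general case follows by monotone convergence.

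Under $\mu_{0y}$, the set $\cC$ contains a string from some point of norm $5DLj$, for each $0\leq j<\lfloor\|y\|/(5DL)\rfloor$. The boxes of radius $2DL$ around these points are disjoint, and they lie in a bounded set independent of $\Lambda$. For large $\Lambda$, \eqref{eq:beur} shows that the sum of $a_u$ over each box is at least $L\chi/(7\Gamma)$. By the Cauchy-Schwarz inequality, the sum of $a_u^2$ over each box is then at least $c_D\chi^2/\Gamma^2$. Summing the last two identities in \eqref{eq:ids} over $u$ gives \eqref{eq:long}.
\end{proof}

We now use analyticity in $k$. Say that a sequence $k_n\to0$ is \textbf{linear} if there is a norm $\tau$ on $\R^2$ such that
\begin{equation}\label{eq:linear}
\tau_{tk_n}/\kappa_{k_n}\to t\tau\qquad\text{for every }t>0.
\end{equation}
Since these are norms, the convergence is uniform on the unit circle.

\begin{proposition}\label{prop:riesz}
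We have
\begin{equation}\label{eq:mono}
\kappa_j/j\leq C\kappa_k/k,\qquad0<k\leq j\leq\alpha/2.
\end{equation}
If there is no linear sequence, then $\kappa_k\geq ck^{1-\delta}$ on $(0,\alpha/2]$ for some $\delta>0$.
\end{proposition}
\begin{proof}
Fix $y\in\Z^2\setminus\{0\}$. The functions $n^{-1}\ln|G_k(ny)|$ are subharmonic in $\Re k>0$. By \eqref{eq:ward0}, they are locally uniformly bounded above and their upper limit is nonpositive. By the Brelot-Cartan theorem \cite{Ran95}, this upper limit agrees off a polar set with a subharmonic function $-u_y$. So $u_y$ is nonnegative and superharmonic, and $u_y(k)=\tau_k(y)$ for almost every $k\in(0,\alpha]$.

The Riesz decomposition \cite{AG01} writes $u_y$ as the sum of a Green potential, the Poisson integral of a measure, and a multiple of $\Re k$. That measure has no atom at $0$, because $\tau_k(y)$ is bounded. For $k>0$, the three terms combine into
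\[
u_y(k)=k\int\phi(w/k)\,\varrho_y(dw),\qquad\phi(w):=\frac{|w|^2}{4\Re w}\ln\Big(1+\frac{4\Re w}{|1-w|^2}\Big).
\]
Here $\varrho_y$ is a nonnegative measure on $\{\Re w\geq0,\,w\neq0\}\cup\{\infty\}$, and $\phi$ is extended by continuity.

For $\eta\in(0,1]$, let $\phi_\eta(w):=\eta^{-1}\int_1^{1+\eta}\phi(w/t)\,dt$. We have $|w|^2/|1+w|^2\leq\phi(w)\leq|w|^2/|1-w|^2$, and the singularity of $\phi$ at $1$ is logarithmic. Hence
\[
c\min(1,|w|^2)\leq\phi_\eta(w)\leq C_\eta\min(1,|w|^2),\qquad\lim_{w\to\infty}\phi_\eta(w)=1.
\]
As $\tau_k(y)$ is nondecreasing in $k$, for $k\leq\alpha/2$ we have
\begin{equation}\label{eq:sandwich}
\frac{\tau_k(y)}{(1+\eta)k}\leq\int\phi_\eta(w/k)\,\varrho_y(dw)\leq\frac{\tau_{(1+\eta)k}(y)}{k}.
\end{equation}
Define the nonincreasing functions
\[
b_y(k):=\int\min(1,|w/k|^2)\,\varrho_y(dw),\qquad B(k):=\sum_{y\neq0}e^{-\|y\|}b_y(k).
\]
Taking $\eta=1$ in \eqref{eq:sandwich}, at $k$ and at $k/2$, gives $b_y(k)\asymp\tau_k(y)/k$ uniformly in $y$. So $B(k)\asymp\kappa_k/k$, which proves \eqref{eq:mono}.

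Suppose that for some $M\geq2$ we have $B(k/M)\geq(1+1/M)B(Mk)$ for all $k\leq1/M$. Then iteration gives $B(k)\geq ck^{-\delta}$, and we are done. Otherwise there are $k_n\leq1/n$ with $B(k_n/n)\leq(1+1/n)B(nk_n)$. For fixed $y$ and $A\geq1$, and for $n\geq2A$,
\[
\int_{|w|\leq Ak_n}\min(1,|w/k_n|^2)\,\varrho_y(dw)\leq2\big[b_y(k_n/n)-b_y(nk_n)\big]=o(B(k_n)).
\]
Since $A$ is arbitrary, $\int\phi_\eta(w/(tk_n))\,\varrho_y(dw)=b_y(k_n)+o(B(k_n))$ for all fixed $t$ and $\eta$. Using \eqref{eq:sandwich} and letting $\eta\downarrow0$, we get
\[
\frac{\tau_{tk_n}(y)}{tk_n}=b_y(k_n)+o(\kappa_{k_n}/k_n).
\]
So any subsequence along which the norms $\tau_{k_n}/\kappa_{k_n}$ converge is linear.
\end{proof}

The next proposition is the hyperscaling relation, together with two bounds whose constants do not depend on the scale.

\begin{proposition}\label{prop:hyper}
For $k\in(0,\alpha/2]$, we have $\chi_k\asymp\kappa_k^2/k^4$. The number $C\sqrt{\chi_k}$ is admissible for a suitable $C$, and
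\begin{equation}\label{eq:tail}
\sum_yG_k(y)e^{(1-\eta)\tau_k(y)}\leq C_\eta\chi_k,\qquad\eta\in(0,1).
\end{equation}
\end{proposition}
\begin{proof}
Write $\kappa=\kappa_k$, $L=L_k$ and $X_k:=\kappa_k^2/k^4$. Let
\[
H=H(k):=\max\Big(1,\sup_{k\leq j\leq\alpha/2}\chi_j/X_j\Big)<\infty.
\]

\emph{Step 1: an admissible $\Gamma$.} Let $\|x\|=r$ and $\rho:=\kappa(1+r)$. Let $t$ be the smallest number in $[k,\alpha/2]$ with $\kappa_t(1+r)\geq1$, and let $t=\alpha/2$ if there is none. In both cases $\kappa_t(1+r)\geq c$. By Lemma \ref{lem:ineq}(iii) and \eqref{eq:mono},
\[
\sqrt{G_t(x)}\leq C\sqrt{H}\,\frac{\kappa_t}{t^2(1+r)}\leq CH\frac{\kappa_t^2}{t^2}\leq CH\frac{\kappa^2}{k^2}.
\]
By \eqref{eq:ric} and the Cauchy-Schwarz inequality, $\partial_\theta\sqrt{G(x)}\leq\chi$. Since $\kappa_j<1/(1+r)$ for $k\leq j<t$, another use of \eqref{eq:mono} gives
\begin{align*}
\sqrt{G_k(x)}-\sqrt{G_t(x)}&\leq C\int_k^t\chi_j\,j\,dj\leq CH\int_k^\infty\min\Big(\frac\kappa k,\frac1{j(1+r)}\Big)^2\frac{dj}j\\
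&\leq CH\frac{\kappa^2}{k^2}\Big(1+\ln_+\frac1\rho\Big).
\end{align*}
Combining these bounds with Lemma \ref{lem:ineq}(iii) at $k$, we obtain
\[
\frac{G_k(x)}{\kappa^2X_k}\leq C\min\Big(H^2\Big(1+\ln_+\frac1\rho\Big)^2,\frac H{\rho^2}\Big)\leq CH^{5/3}\Big(1+\ln_+\frac1\rho\Big)^{4/3}\rho^{-2/3}.
\]
The right side decreases in $r$, and its sum over $r<L$ is at most $CH^{5/3}/\kappa$. Also $X_k\geq c$ by \eqref{eq:mono}. So $\Gamma_k:=CH^{5/6}\sqrt{X_k}$ is admissible.

\emph{Step 2: exponential moments.} Let $\eta\in(0,1/4]$, and let $q\in\R^2$ satisfy $q\cdot y\leq(1-2\eta)\tau_k(y)$ for all $y$. For $\theta'\in[\theta,\theta+\eta(\alpha-\theta)]$, let $k'$ be the corresponding parameter, and put $\Psi(\theta'):=\sum_yG_{k'}(y)e^{q\cdot y}$.

Concavity gives $\tau_{k'}\geq(1-\eta)\tau_k$, so $\Psi$ is finite. We also have $k^2/2\leq k'^2\leq k^2$, and so $\chi_{k'}\leq8\chi_k$ by \eqref{eq:chi}. It follows that $L_{k'}\asymp L$ and $\Gamma_{k'}\leq C\Gamma_k$. Apply \eqref{eq:T} at $k'$ with $f(u)=e^{q\cdot u}$, and sum over $\|v\|\geq L_{k'}$. Since $|q\cdot z|\leq C$ for $\|z\|\leq L_{k'}$, we get
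\[
\Psi'\geq\frac{cL}{\Gamma_k}\,\Psi\,(\Psi-C_1\chi_k).
\]
If $\Psi(\theta)\geq2C_1\chi_k$, then the same is true on the whole interval. In that case, integrating $-(1/\Psi)'\geq cL/(2\Gamma_k)$ gives $\Psi(\theta)\leq C\Gamma_k/(L\eta k^2)\leq CH^{5/6}X_k/\eta$.

We can choose at most $C_\eta$ such vectors $q$ with $\max_qq\cdot y\geq(1-3\eta)\tau_k(y)$ for all $y$. Therefore
\begin{equation}\label{eq:pre}
\sum_yG_k(y)e^{(1-3\eta)\tau_k(y)}\leq C_\eta\big(\chi_k+H^{5/6}X_k\big).
\end{equation}

\emph{Step 3: $H$ is bounded.} Suppose that $\chi_k\geq H^{5/6}X_k$. Then \eqref{eq:pre} with $\eta=1/4$ shows that the hypothesis of \eqref{eq:long} holds with $D$ independent of $k$. So $\partial_\theta\ln G((n,0))\geq cn\chi_k/\Gamma_k$ for large $n$. By convexity, this derivative is at most the difference quotient between $\theta$ and $(\alpha+\theta)/2$, which is at most $n(2\kappa/(\alpha-\theta)+o(1))$. Hence $\chi_k\leq C\Gamma_k\kappa/k^2\leq CH^{5/6}X_k$.

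Thus $\chi_k/X_k\leq CH(k)^{5/6}$ for every $k$. As $H$ is nonincreasing, this gives $H\leq CH^{5/6}$, so $H\leq C$.

\emph{Step 4: the lower bound on $\chi_k$.} Split the sum in Lemma \ref{lem:ineq}(iv) at $\|y\|=DL$, and apply the Cauchy-Schwarz inequality to each part. Using \eqref{eq:pre} with $\eta=1/4$ for the outer part, we get
\[
\frac{\alpha}{k^2}\leq(2DL+1)\sqrt{\chi_k}+\frac{Ce^{-D/16}\sqrt{X_k}}{\kappa}.
\]
Since $\sqrt{X_k}/\kappa=k^{-2}$, a large fixed $D$ gives $\chi_k\geq cX_k$. So $\chi_k\asymp X_k$, and the other two assertions follow from Step 1 and \eqref{eq:pre}.
\end{proof}

It remains to exclude linear sequences. We will show that one would produce a measure of the kind ruled out by the following lemma. Let $U_r:=[-r,r]^2$, with interior $U_r^\circ$.

\begin{lemma}\label{lem:geom}
Let $\tau$ be a norm on $\R^2$, and let $K:=\{q:q\cdot x\leq\tau(x)\text{ for all }x\}$. No probability measure $P$ on $\R^2$ satisfies, with some positive constants $c,C,C_D$, all three of
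\begin{gather}
\int e^{(1-s)\tau(x)}P(dx)\leq C/s,\qquad s\in(0,1/2],\label{eq:P1}\\
\int e^{(1-s)q\cdot x}P(dx)\geq c/s,\qquad s\in(0,1/2],\ q\in\partial K,\label{eq:P2}\\
P(a+U_D^\circ)P(b+U_D^\circ)^2\leq C_DP(a+b+U_{2D+1})P(b+U_{3D+1}),\label{eq:P3}
\end{gather}
where \eqref{eq:P3} is required for all $D\geq1$ and all $a,b\in\R^2$ with $\|a\|\geq D+3$.
\end{lemma}
\begin{proof}
Suppose that $P$ does. Here constants may depend on $P$ and $\tau$. Let $W:=e^\tau P$ and $d_q(x):=\tau(x)-q\cdot x\geq0$. Then
\begin{equation}\label{eq:W}
\int e^{-s\tau}dW\leq\frac Cs,\qquad\int e^{-s\tau-d_q/2}dW\geq\frac cs.
\end{equation}
In particular, $W(\tau\leq R)\leq CR$ for $R\geq2$.

We first show that $K$ is a polygon. Let $\varpi$ be a weak limit point, as $s\downarrow0$, of the images under $x\mapsto x/\tau(x)$ of the measures $se^{-s\tau}W$ restricted to $x\neq0$. This is a finite measure on $\{\tau=1\}$. For $\eta>0$, the region $\{d_q\geq\eta\tau\}$ contributes a bounded amount to the second integral in \eqref{eq:W}. Hence $\varpi(d_q\leq\eta)\geq c$ for all $\eta$, and so $\varpi(d_q=0)\geq c$.

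At all but countably many $q\in\partial K$ the supporting line is unique. For such $q$, the set $\{\tau=1,\,d_q=0\}$ consists only of the outer normal to that line. Since $\varpi$ has finitely many atoms of mass at least $c$, only finitely many lines occur. So $K$ is a polygon.

Take an edge of $K$, with outer normal $z$ normalized by $\tau(z)=1$, and a point $q$ in its relative interior. Since $K$ contains a half-disk centered at $q$, we have $d_q(x)\geq c\operatorname{dist}(x,\R_+z)$. By the first bound in \eqref{eq:W}, the points at distance more than $A$ from this ray contribute at most $Ce^{-cA}/s$ to the second integral. The points with $\tau>A/s$ contribute at most $Ce^{-A/2}/s$. We fix $A$ large and cover the remaining region by boxes. This shows that for large $D$, any fixed $j_0$, and all large $R$,
\begin{equation}\label{eq:beam}
\sum_{j=j_0}^RW(jz+U_D^\circ)\geq cR.
\end{equation}

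Now let $z,z'$ be the normals of two edges meeting at a vertex $q_0$. They are linearly independent, and $\tau(jz+lz')=q_0\cdot(jz+lz')=j+l$ for $j,l\geq0$. Fix $D$ so that \eqref{eq:beam} holds for both, and fix $j_0$ with $j_0\|z\|\geq D+3$. Multiplying \eqref{eq:P3} by $e^{j+2l}$ gives, for $j,l\geq j_0$,
\[
W(jz+U_D^\circ)\,\frac{W(lz'+U_D^\circ)^2}{W(lz'+U_{3D+1})}\leq CW(jz+lz'+U_{2D+1}),
\]
where $0/0:=0$. Sum over $j_0\leq j,l\leq R$. The boxes have bounded overlap, so the right side sums to at most $CR$, and likewise $\sum_lW(lz'+U_{3D+1})\leq CR$. By \eqref{eq:beam} and the Cauchy-Schwarz inequality, the left side sums to at least $cR^2$. This is a contradiction for large $R$.
\end{proof}

\begin{proposition}\label{prop:nolinear}
There is no linear sequence.
\end{proposition}
\begin{proof}
Suppose that \eqref{eq:linear} holds. Write $k,\kappa,L,\chi,G$ for the quantities at $k_n$. Since $\kappa_{tk}\leq\kappa_\alpha$ and $t$ is arbitrary, $\kappa\to0$. Define the probability measures
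\[
P_n:=\chi^{-1}\sum_yG(y)\delta_{\kappa y}.
\]
By \eqref{eq:tail} and \eqref{eq:linear}, $\limsup_n\int e^{(1-s)\tau}dP_n<\infty$ for each $s\in(0,1)$. So along a subsequence, $P_n$ converges weakly to a probability measure $P$, and the integrals in \eqref{eq:P2} converge as well. We check that $P$ has the three properties in Lemma \ref{lem:geom}.

\emph{Proof of \eqref{eq:P1}.} Let $\varphi:\R^2\to[0,1]$ be continuous and supported in $\{\tau\leq A\}$. For $\Re\zeta>0$, put
\[
f_n(\zeta):=\chi^{-1}\sum_yG_{k\zeta}(y)\varphi(\kappa y)e^{(\zeta-s)\tau(\kappa y)}.
\]
By \eqref{eq:ward} and \eqref{eq:chi}, there is a measure $\pi_n$ on $[0,\infty)$, of mass at most one, such that for $|\zeta|\leq\alpha/k$,
\begin{equation}\label{eq:scaled}
\chi^{-1}\sum_y|G_{k\zeta}(y)|\leq3\int\frac{(p+1)^2}{|p+\zeta^2|^2}\,\pi_n(dp)\leq\frac{C(1+|\zeta|)^4}{(\Re\zeta)^4}.
\end{equation}
By Montel's theorem, a further subsequence converges to an analytic function $f$. It satisfies $f(1)=\int\varphi e^{(1-s)\tau}dP$, and $|f(\zeta)|\leq C_s(1+|\zeta|)^4e^{A\Re(\zeta-s)}$ for $\Re\zeta\geq s$. For real $t\geq1$, we use \eqref{eq:tail} at $tk$, together with \eqref{eq:linear} and $\chi_{tk}\leq\chi$. This gives $0\leq f(t)\leq C_\eta e^{\eta At}$ for every $\eta\in(0,1)$.

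By the Phragm\'en-Lindel\"of principle in each of the two quadrants, $f(\zeta)\zeta^{-4}e^{-\eta A\zeta}$ is bounded in $\Re\zeta\geq s$. Applying the Poisson inequality to it and letting $\eta\downarrow0$, we get
\begin{equation}\label{eq:poisson}
\ln f(1)\leq\int\ln|f(s+it)|\,\omega(dt),\qquad\omega(dt):=\frac{(1-s)\,dt}{\pi((1-s)^2+t^2)}.
\end{equation}
Let $g(t):=(s^2+t^2)/(1+t^2)$. We claim that, uniformly in $p\geq0$,
\[
\int\frac{g(t)(p+1)^2}{|p+(s+it)^2|^2}\,\frac{dt}{1+t^2}\leq\frac Cs.
\]
By symmetry take $t\geq0$, and note that $|p+(s+it)^2|^2=(s^2+(t-\sqrt p)^2)(s^2+(t+\sqrt p)^2)$. If $p\leq1$ or $t\geq\sqrt p/2$, the integrand is at most $16/(s^2+(t-\sqrt p)^2)$. Otherwise it is at most $16/(1+t^2)$. This proves the claim.

The exponential in $f_n$ has modulus one on $\Re\zeta=s$. So \eqref{eq:scaled}, the claim and Fatou's lemma give $\int g(t)|f(s+it)|\,\omega(dt)\leq C/s$. Also $\int\ln(1/g)\,d\omega\leq C$. Jensen's inequality and \eqref{eq:poisson} now give $f(1)\leq C/s$, with $C$ independent of $\varphi$. Let $\varphi\uparrow1$.

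\emph{Proof of \eqref{eq:P2}.} For $N>0$, let $\psi(y):=\min((\kappa q\cdot y)_+,N)$. This function is subadditive and at most $2\kappa\|y\|$. Put $\Phi(t):=\chi^{-1}\sum_yG(y)e^{t\psi(y)}\geq1$ for $t\geq0$.

By Proposition \ref{prop:hyper}, \eqref{eq:long} holds with $\Gamma=C\sqrt\chi$ and with $D$ independent of $n$. Therefore $\psi G\leq CG+C\chi^{-1}G*G$. By subadditivity, $\Phi'\leq C\Phi^2$, and so
\[
1/\Phi(1-s)\leq1/\Phi(1+s)+2Cs.
\]
Since $q\in\partial K$, some $y\in\Z^2$ has $(1+s)q\cdot y>\tau(y)$. For large $n$, we then have $(1+s)\kappa q\cdot y>\tau_k(y)$, and the multiples of $y$ make $\Phi(1+s)$ diverge as $N\to\infty$. Hence $1+\int e^{(1-s)q\cdot x}dP_n\geq c/s$. The integral is at least one by symmetry, so \eqref{eq:P2} follows on letting $n\to\infty$.

\emph{Proof of \eqref{eq:P3}.} Let $V$ and $Y$ be the sets of $y\in\Z^2$ with $\kappa y\in a+U_D$ and $\kappa y\in a+b+U_{2D+1}$, respectively. For large $n$, every $v\in V$ has $\|v\|\geq L$. If $v\in V$ and $\|w-v\|<L$, then $G(w,Y)\geq\chi P_n(b+U_D)$. So \eqref{eq:T}, with $f=1_Y$ and $\Gamma=C\sqrt\chi$, gives
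\[
T(0,V,Y)\geq cL\chi^{3/2}P_n(a+U_D)P_n(b+U_D).
\]
On the other hand, $G(V,Y)\leq C_DL^2\chi P_n(b+U_{3D+1})$. So Lemma \ref{lem:ineq}(i) gives
\[
T(0,V,Y)^2\leq C_DL^2\chi^3P_n(a+U_D)P_n(a+b+U_{2D+1})P_n(b+U_{3D+1}).
\]
Comparing the two bounds proves \eqref{eq:P3} for $P_n$. The boxes are open on the left of \eqref{eq:P3} and closed on the right, so the inequality passes to the weak limit.

Thus $P$ contradicts Lemma \ref{lem:geom}.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $\tilde\nu([0,j^2])\asymp\kappa_j^2$ for $j\in(0,\alpha/2]$. By \eqref{eq:chi} and Proposition \ref{prop:hyper},
\[
\tilde\nu([0,j^2])\leq4j^4\chi_j\leq C\kappa_j^2.
\]
For the lower bound, let $k=j/A$ with $A\geq1$. By \eqref{eq:chi}, Proposition \ref{prop:hyper} and \eqref{eq:mono},
\[
\int_{p>j^2}\frac{\tilde\nu(dp)}{(p+k^2)^2}\leq4\chi_j\leq\frac{C\kappa_j^2}{j^4}\leq\frac{C\chi_k}{A^2}.
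\]
Fix $A$ so that the right side is at most $\chi_k/4$. Then \eqref{eq:chi} gives $\tilde\nu([0,j^2])\geq k^4\chi_k/4\geq c\kappa_k^2\geq c\kappa_j^2$, where the last step uses \eqref{eq:mono}.

Now take $k^2=2\alpha\epsilon-\epsilon^2$ and $j^2=2\alpha\epsilon+\epsilon^2$, with $\epsilon$ small. Then $k$ corresponds to $\theta=\alpha-\epsilon$, and $\nu([\alpha,\alpha+\epsilon])\asymp\tilde\nu([0,j^2])$. By monotonicity and \eqref{eq:mono}, $\kappa_j\asymp\kappa_k$. Therefore
\[
\nu([\alpha,\alpha+\epsilon])\asymp\kappa_k^2\asymp k^4\chi_k,
\]
which is \eqref{eq:main2}. Finally, Propositions \ref{prop:riesz} and \ref{prop:nolinear} give $\kappa_k^2\geq ck^{2-2\delta}\geq c\epsilon^{1-\delta}$, which proves \eqref{eq:main1}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aiz82} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86 (1982).
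\bibitem{ABF87} M. Aizenman, D. J. Barsky and R. Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).
\bibitem{AG01} D. H. Armitage and S. J. Gardiner. \emph{Classical Potential Theory}. Springer, 2001.
\bibitem{BBCKK04} M. Biskup, C. Borgs, J. T. Chayes, L. J. Kleinwaks and R. Koteck\'y. Partition function zeros at first-order phase transitions: a general analysis. \emph{Comm. Math. Phys.} 251 (2004).
\bibitem{BCS26} N. Borgnia, J.-H. Chung and J. Shapiro. Comparing the Lee-Yang gap with the mass gap in the sub-critical planar Ising model. arXiv:2609.25348.
\bibitem{CJN} F. Camia, J. Jiang and C. M. Newman. Monotonicity of Ursell functions in the Ising model. \emph{Comm. Math. Phys.} 401 (2023). Erratum, arXiv:2611.09151.
\bibitem{Car85} J. L. Cardy. Conformal invariance and the Yang-Lee edge singularity in two dimensions. \emph{Phys. Rev. Lett.} 54 (1985).
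\bibitem{Car23} J. Cardy. The Yang-Lee edge singularity and related problems. arXiv:2305.13288.
\bibitem{CHJR19} I. Chio, C. He, A. L. Ji and R. K. W. Roeder. Limiting measure of Lee-Yang zeros for the Cayley tree. arXiv:1806.00403.
\bibitem{Fis78} M. E. Fisher. Yang-Lee edge singularity and $\phi^3$ field theory. \emph{Phys. Rev. Lett.} 40 (1978).
\bibitem{Gla24} N. Gladkov. Percolation inequalities and decision trees. Preprint, 2024.
\bibitem{GRS75} F. Guerra, L. Rosen and B. Simon. Correlation inequalities and the mass gap in $P(\phi)_2$. III. \emph{Comm. Math. Phys.} 41 (1975).
\bibitem{JN} J. Jiang and C. M. Newman. Thermodynamic limit of the first Lee-Yang zero. arXiv:2210.03602.
\bibitem{KG71} P. J. Kortman and R. B. Griffiths. Density of zeros on the Lee-Yang circle for two Ising ferromagnets. \emph{Phys. Rev. Lett.} 27 (1971).
\bibitem{LY52} T. D. Lee and C. N. Yang. Statistical theory of equations of state and phase transitions. II. Lattice gas and Ising model. \emph{Phys. Rev.} 87 (1952).
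\bibitem{MMS77} A. Messager and S. Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977).
\bibitem{PL74} O. Penrose and J. L. Lebowitz. On the exponential decay of correlation functions. \emph{Comm. Math. Phys.} 39 (1974).
\bibitem{Ran95} T. Ransford. \emph{Potential Theory in the Complex Plane}. Cambridge University Press, 1995.
\bibitem{Shl86} S. B. Shlosman. Signs of the Ising model Ursell functions. \emph{Comm. Math. Phys.} 102 (1986).
\bibitem{Wan26} Q. Wang. The Lee-Yang edge exponent via logarithmic averaging. arXiv:2603.29195.
\end{thebibliography}

\end{document}
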